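# Hyperscaling for nearest-neighbor percolation in $d\le 6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the hyperscaling relation between the volume exponent $\delta$ and the two-point exponent $\eta$ for critical bond percolation on $\mathbb Z^d$ with $2\le d\le 6$. If $\eta$ exists, then so do $\delta$ and the fractal dimension $d_f$, with $\delta=(d+2-\eta)/(d-2+\eta)$ and $d_f=(d+2-\eta)/2$. For $d\ge3$, earlier proofs required an unproved bound on critical crossing probabilities. Our result comes from a two-sided comparison of the volume tail with the two-point function, valid on every transitive graph. It also yields an unconditional form of the relation, in which no exponent is assumed to exist. In $d=3$, if $\eta$ exists and is non-positive, as simulations indicate, we further identify the one-arm exponent and show that spanning clusters do not proliferate polynomially.

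The proof consists of (a) an exact expansion of the volume tail along the exploration of a cluster; (b) two bounds on its terms; (c) a rearrangement argument; and (d) a diffusive estimate, through which the dimension enters.

## 1 Introduction

### 1.1 Motivation

The prediction that six is the upper critical dimension of percolation has two halves. Above six dimensions, critical exponents should take their mean-field values. This follows from the triangle condition [3, 5], which Hara and Slade [16] verified in high dimensions, and Fitzner and van der Hofstad [13] for the nearest-neighbor model in $d\ge11$.

In $d\le6$, the exponents should instead obey *hyperscaling*. The heuristic is that a box contains only a few large critical clusters, so that two vertices lying in large clusters have a good chance of lying in the same one. This gives
$$(2-\eta)(\delta+1)=d(\delta-1).\tag{1.1}$$
Kesten [20] proved (1.1) for $d=2$. Borgs, Chayes, Kesten and Spencer [8] derived hyperscaling in general dimension from the existence of one exponent, together with the postulate that critical crossing probabilities stay bounded away from one. That postulate is open for $d=3,4,5$. Hutchcroft [18] proved the inequality "$\le$" in (1.1). The reverse inequality is the half that distinguishes low from high dimensions, since it is false for $d\ge 11$.

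In this paper we prove the reverse inequality for all $d\le6$, with no assumption on crossing probabilities.

### 1.2 Model

Let $G$ be an infinite, connected, locally finite, vertex-transitive graph with root $o$. The main example is the nearest-neighbor lattice $\mathbb Z^d$ with $o=0$. Bonds are independently occupied with probability $p$, and $\mathscr C(x)$ denotes the cluster of $x$. We write $\mathscr C=\mathscr C(o)$ and
$$\tau_p(x,y)=\mathbb P_p(x\leftrightarrow y),\qquad \tau_p(x)=\tau_p(o,x),\qquad \pi_p(n)=\mathbb P_p(|\mathscr C|\ge n).$$
The susceptibility $\chi(p)=\mathbb E_p|\mathscr C|$ is finite for $p<p_c$ [1, 12]. For a function $f$ on the vertices and a finite set $W$, put $f(W)=\sum_{x\in W}f(x)$. Let
$$M(W)=\max_x|\mathscr C(x)\cap W|.$$

On $\mathbb Z^d$, let $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$. We say that $\eta$, $\delta$ or $d_f$ *exists* when, respectively,
$$\tau_{p_c}(x)=|x|^{-(d-2+\eta)+o(1)},\qquad \pi_{p_c}(n)=n^{-1/\delta+o(1)},\qquad \mathbb E_{p_c}M(\Lambda_r)=r^{d_f+o(1)}.$$
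The value $\delta=\infty$ is allowed.

### 1.3 Results

**Theorem 1.1 (Hyperscaling).** *Let $2\le d\le6$. If $\eta$ exists, then $\delta$ and $d_f$ exist, and*
$$\delta=\frac{d+2-\eta}{d-2+\eta},\qquad d_f=\frac{d+2-\eta}{2}.$$

Behind this theorem is an inequality that involves no geometry. For a parameter $\delta>1$, define
$$A_\delta(p)=\sup_{0<|W|<\infty}|W|\Big(\frac{\tau_p(W)}{|W|}\Big)^{(\delta+1)/2},\qquad B_\delta(p)=\sup_{n\ge1}\,n\,\pi_p(n)^{\delta}.$$

**Theorem 1.2 (The two-point function determines the volume tail).** *For each $\delta>2$ there are constants $0<c_\delta<C_\delta<\infty$ such that, for every $G$ as above and every $0<p\le p_c$,*
$$c_\delta A_\delta(p)\le B_\delta(p)\le C_\delta A_\delta(p).$$
*The first inequality holds for all $\delta>1$.*

The first inequality is essentially that of [18]. The second is the main new estimate of this paper.

The following two exponents are always defined, with $\inf\varnothing=\infty$:
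$$\delta_*=\inf\{\delta>1: B_\delta(p_c)<\infty\},\qquad q_*=\inf\Big\{q>1:\sum_x\tau_{p_c}(x)^q<\infty\Big\}.$$
When $\delta$ and $\eta$ exist, the identity $\delta_*=2q_*-1$ is (1.1).

**Theorem 1.3 (Unconditional hyperscaling).** *On $\mathbb Z^d$ with $2\le d\le6$,*
$$\delta_*=2q_*-1.$$
*For $d\ge7$, either this identity holds or the triangle condition holds.*

Thus, in the dimensions $7\le d\le10$ not covered by [13], hyperscaling is the only alternative to mean-field behavior.

Bounded-ratio information on the two-point function gives bounded-ratio conclusions.

**Theorem 1.4 (Tightness of the number of large clusters).** *Suppose that $\tau_{p_c}(x)\asymp|x|^{-b}$ on $\mathbb Z^d\setminus\{0\}$, with $0<b<2d/3$. Put $\delta=2d/b-1$ and $d_f=d-b/2$. Then*
$$\pi_{p_c}(n)\asymp n^{-1/\delta},\qquad \mathbb E_{p_c}M(\Lambda_r)\asymp r^{d_f}.$$
*The expected number of clusters with at least $\varepsilon r^{d_f}$ vertices in $\Lambda_r$ is at most $C\varepsilon^{-1-1/\delta}$, uniformly in $r\geq1$ and $\varepsilon>0$.*

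Our last result controls all long clusters, whatever their volume. Let $N_r$ be the number of clusters that meet $\Lambda_r$ and have sup-norm diameter at least $r$.

**Theorem 1.5 (One-arm exponent and spanning clusters).** *Let $d\ge2$. If $\eta$ exists and $0<d-2+\eta\le1$, then*
$$\mathbb P_{p_c}(0\leftrightarrow\partial\Lambda_r)=r^{-(d-2+\eta)/2+o(1)},\qquad \mathbb E_{p_c}N_r\le r^{o(1)}.$$

For $d=3$ the condition reads $-1<\eta\le0$. Simulations give $\eta\approx-0.046$ [24].

We do not prove that $\eta$ exists, that crossing probabilities are bounded away from one, or the scaling relations that involve $p\ne p_c$.

## 2 Overview of the proof

### 2.1 Philosophy of the proof

The events "$x\in\mathscr C$" and "$x$ lies in a large cluster other than $\mathscr C$" are mutually exclusive. If we reveal $\mathscr C$ bond by bond, their negative covariance accumulates at the bonds on which the fate of $x$ hinges. Summing over $x$ expresses $\pi_p(n)$ through overlaps of pairs of conditionally independent branches of the cluster. We then show that large branches are rare, and that no branch can be dense in a predictable set.

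The argument has four parts:

- (a) the expansion, in Proposition 2.1;
- (b) the bounds on branches, in Propositions 2.2 and 2.3;
- (c) the analysis that turns these into Theorem 1.2;
- (d) the bound $q_*\ge3/2$ for $d\le6$, in Proposition 2.4.

We omit $p$ from the notation when it is fixed.

### 2.2 Part (a): The expansion

Assume that all clusters are almost surely finite, and enumerate the bonds of $G$. Start from $X_0=\{o\}$. At step $t\ge1$, let $e_t$ be the first unrevealed bond with exactly one endpoint in $X_{t-1}$, and call its other endpoint $v_t$. Reveal its state $\omega_t\in\{0,1\}$. Set $X_t=X_{t-1}\cup\{v_t\}$ if it is occupied, and $X_t=X_{t-1}$ otherwise. The process stops after $T\le\deg(o)|\mathscr C|$ steps, with $X_T=\mathscr C$.

Let $\mathcal F_t$ be generated by the first $t$ steps, and write $\mathbb P_t=\mathbb P(\,\cdot\mid\mathcal F_{t-1})$, with expectation $\mathbb E_t$. For $1\le t\le T$, let $\mathscr C_t^0$ and $\mathscr C_t^1$ be the clusters of $o$ when $e_t$ is made vacant and occupied, respectively. The *branch* at step $t$ is
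$$D_t=\mathscr C_t^1\setminus\mathscr C_t^0.$$
Put $D_t=\varnothing$ for $t>T$, and let $D_0=\mathscr C$ and $\mathbb P_0=\mathbb P$. For fixed $n\ge1$, define
$$f_t(x)=\mathbb P_t(x\in D_t),\qquad g_t(x)=\mathbb P_t(x\in D_t,\ |D_t|\ge n),\qquad a_t(k)=\mathbb P_t(|D_t|\ge k).$$
For $p<p_c$, we equip processes indexed by $t\geq0$ with the inner product
$$\langle F,F'\rangle=\frac1\chi\,\mathbb E\Big[F_0F_0'+p(1-p)\sum_{t\ge1}F_tF_t'\Big]$$
and the corresponding norm $\|\cdot\|$.

**Proposition 2.1 (Expansion of the volume tail).** *For $p<p_c$ and $n\ge1$,*
$$\pi(n)=\sum_x\langle f(x),g(x)\rangle.$$

### 2.3 Part (b): Bounds on the branches

**Proposition 2.2 (Large branches are rare).** *For every $k\ge1$,*
$$\mathbb E\exp\Big(\frac{p(1-p)}{24}\sum_{t\ge1}a_t(k)^2-\frac{|\mathscr C|}{2k}\Big)\le1.\tag{2.1}$$
*If $p<p_c$, then $\|a(k)\|^2\le13/k$.*

Call a positive integer $m$ *admissible* for a finite nonempty set $W$ if $\mathbb P(M(W)\ge m)\le1/e$. This forces $m\ge2$. Counting connected pairs, or vertices in large clusters, gives
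$$\mathbb P(M(W)\ge m)\le\min\Big\{\frac1{m^2}\sum_{x,y\in W}\tau(x,y),\ \frac{|W|\,\pi(m)}{m}\Big\}.\tag{2.2}$$

**Proposition 2.3 (Branches are not dense).** *Almost surely, for all $t\ge0$, all finite nonempty $W$, all $m$ admissible for $W$, and all integers $\ell\ge0$,*
$$f_t(W)\le5\sum_{k\le m}a_t(k),\tag{2.3}$$
$$g_t(W)\le(2\ell+1)\,m\,a_t(n)+4e^{-\ell}\,m\,a_t(m).\tag{2.4}$$
*The case $t=0$ of (2.3) holds for every $p$, and reads*
$$\tau(W)\le5\sum_{k\le m}\pi(k).\tag{2.5}$$

### 2.4 Part (c): The analysis

*Proof of Theorem 1.2.* Both $\tau_p(x)$ and $\pi_p(n)$ are nondecreasing and left-continuous in $p$. It therefore suffices to treat $p<p_c$. Constants below depend only on $\delta$.

**The second inequality.** Let $A=A_\delta(p)\ge1$, and put
$$\mu_j=A^{1/(\delta+1)}2^{j\delta/(\delta+1)},\qquad m_j=\lceil e\mu_j\rceil\le4\mu_j\qquad(j\ge0).$$
Note that $\mu_j/2^j=(A/\mu_j)^{1/\delta}$. By transitivity, $\sum_{x,y\in W}\tau(x,y)\le\mu_j^2$ whenever $|W|=2^j$. Hence, by (2.2), $m_j$ is admissible for *every* set of size $2^j$.

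Fix $t$. Choose distinct vertices $x_1,x_2,\dots$ that cover the support of the summable function $f_t$, with $f_t(x_i)$ nonincreasing. Let $W_{t,j}=\{x_1,\dots,x_{2^j}\}$, and set
$$F^j_t=f_t(W_{t,j}),\qquad G^j_t=g_t(W_{t,j}).$$
If $2^{j-1}<i\le2^j$, then $f_t(x_i)\le2^{1-j}F_t^j$. Consequently
$$\sum_xf_t(x)g_t(x)\le\sum_{j\ge0}2^{1-j}F_t^jG_t^j.$$
Proposition 2.1 and the Cauchy–Schwarz inequality give
$$\pi(n)\le\sum_{j\ge0}2^{1-j}\|F^j\|\,\|G^j\|.\tag{2.6}$$

By (2.3), Proposition 2.2 and $g_t\le f_t$,
$$\|G^j\|\le\|F^j\|\le C\sum_{k\le m_j}k^{-1/2}\le C\sqrt{m_j}.$$
When $m_j\le n$, we apply (2.4) with $\ell=\lceil\log(n/m_j)\rceil$ and obtain
$$\|G^j\|\le C\,m_j\,n^{-1/2}\log(en/m_j).$$
Let $\varphi(s)=\sqrt s\,\log(e/s)$ for $s\le1$, and $\varphi(s)=1$ for $s>1$. Then (2.6) becomes
$$\pi(n)\le C\sum_{j\ge0}\frac{m_j}{2^j}\,\varphi\Big(\frac{m_j}n\Big)\le C\Big(\frac An\Big)^{1/\delta}\sum_{j\ge0}\Big(\frac{m_j}n\Big)^{-1/\delta}\varphi\Big(\frac{m_j}n\Big).$$
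The sequence $m_j$ is comparable to a geometric sequence, and $0<1/\delta<1/2$. The last sum is therefore bounded uniformly in $A$ and $n$. This proves $B_\delta\le C_\delta A_\delta$.

**The first inequality.** Let $\delta>1$ and $B=B_\delta(p)\ge1$. Given $W$, put $\mu=B^{1/(\delta+1)}|W|^{\delta/(\delta+1)}$. The second bound in (2.2) shows that $\lceil e\mu\rceil$ is admissible. By (2.5),
$$\tau(W)\le C\mu\,(B/\mu)^{1/\delta}=C|W|\,(B/|W|)^{2/(\delta+1)}.$$
Thus $A_\delta\le CB_\delta$. ∎

### 2.5 Part (d): The role of the dimension

Theorem 1.2 gives hyperscaling as soon as $q_*\ge3/2$. The following proposition supplies this bound.

**Proposition 2.4 (Slow decay in low dimensions).** *Let $d\geq2$. If $\sum_{x\in\mathbb Z^d}\tau_{p_c}(x)^q<\infty$ for some $q<3/2$, then $d>6$.*

### 2.6 Relations to the literature

**Hyperscaling.** Hyperscaling inequalities go back to Chayes and Chayes [9] and Tasaki [23], who showed that the full set of mean-field exponents is incompatible with $d<6$. Hutchcroft [19] proved hyperscaling identities for long-range percolation in its effectively long-range, low-dimensional regime, by varying a cut-off on the long bonds. The absence of percolation at $p_c$ was recently established in all dimensions through the reduction of Kozma and Nitzan [21]; see [15]. We do not use that result.

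**Origins of the tools.** Proposition 2.1 rests on the martingale decomposition of a covariance along a decision tree, in the spirit of Gladkov's inequalities [14]. Proposition 2.2 is a multi-scale relative of the fluctuation bound of Aizenman, Kesten and Newman [2], of the two-ghost inequality [17], and of the entropy bounds in [10]. Lemma 4.1 is a version of Hutchcroft's universal tightness inequality [18], and we follow his proof.

In part (d), we split a connection into clusters at a lower density, as in [11] and [7]; the latter also controls the errors by square diagrams. We replace mixing estimates by a sign, which is analogous to the one behind Ball's Markov type inequality [4].

**Organization of this paper.** Section 3 derives the expansion, and Section 4 proves the bounds on the branches. Section 5 proves Proposition 2.4. Section 6 completes the proofs of the results on $\mathbb Z^d$.

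## 3 The expansion

We first describe the law of a branch.

**Lemma 3.1 (Markov property of branches).** *Let $1\le t\le T$. Under $\mathbb P_t$, the following hold.*

*(i) Given $\mathscr C_t^0$, the branch $D_t$ is empty if $v_t\in\mathscr C_t^0$. Otherwise it has the law of the percolation cluster of $v_t$ in $G\setminus\mathscr C_t^0$.*

*(ii) For $S\ne\varnothing$, the law of $\mathscr C_t^0$ given $D_t=S$ is stochastically dominated by the law of $\mathscr C_t^0$.*

*Proof.* The bond $e_t$ and all previously revealed bonds touch $X_{t-1}\subseteq\mathscr C_t^0$. The event $\{\mathscr C_t^0=S\}$ depends only on bonds touching $S$. The remaining bonds are therefore still independent with parameter $p$, which gives (i).

For (ii), we may assume that $v_t\in S$ and $S\cap X_{t-1}=\varnothing$. Then $\{D_t=S\}$ says that $S$ is the cluster of $v_t$ when $e_t$ is made vacant. This event depends only on bonds touching $S$. On it, $\mathscr C_t^0$ equals the cluster of $o$ in $G\setminus S$. That cluster is independent of the event, and is contained in $\mathscr C_t^0$ in every configuration. ∎

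*Proof of Proposition 2.1.* Fix $x$, and consider the bounded martingales
$$Y_t=\mathbb P(x\in\mathscr C\mid\mathcal F_t),\qquad Z_t=\mathbb P\big(x\notin\mathscr C,\ |\mathscr C(x)|\ge n\mid\mathcal F_t\big).$$
Switching $e_t$ from vacant to occupied creates the first event exactly when $x\in D_t$. It never creates the second event, and destroys it exactly when $x\in D_t$ and $|D_t|\ge n$. Thus, for $1\le t\le T$,
$$Y_t-Y_{t-1}=(\omega_t-p)f_t(x),\qquad Z_t-Z_{t-1}=-(\omega_t-p)g_t(x).\tag{3.1}$$
At time $T$ the cluster is known, so $Y_TZ_T=0$. Orthogonality of martingale increments and bounded convergence give
$$Y_0Z_0=p(1-p)\,\mathbb E\sum_{t\ge1}f_t(x)g_t(x).$$
Here $Y_0=\tau(x)=f_0(x)$. By transitivity, $Z_0=\pi(n)-g_0(x)$. Summing over $x$ and dividing by $\chi$ completes the proof. ∎

## 4 Proof of the bounds

### 4.1 Proof of Proposition 2.2

Let $H_t=\mathbb E[e^{-|\mathscr C|/k}\mid\mathcal F_t]$. For $1\le t\le T$ and $i\in\{0,1\}$, put $H^i=\mathbb E_t\,e^{-|\mathscr C_t^i|/k}$. Define $y_t\in[0,1)$ by $H^1=(1-y_t)H^0$. By Lemma 3.1(ii),
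$$H^0-H^1=\mathbb E_t\Big[e^{-|\mathscr C_t^0|/k}\big(1-e^{-|D_t|/k}\big)\Big]\ge H^0\,\mathbb E_t\big[1-e^{-|D_t|/k}\big].$$
Hence
$$y_t\ge(1-e^{-1})\,a_t(k).\tag{4.1}$$

Since $H_{t-1}=(1-py_t)H^0$ and $H_t=H^{\omega_t}$,
$$\Big(\mathbb E_t\sqrt{H_t/H_{t-1}}\Big)^2=\frac{\big(1-p+p\sqrt{1-y_t}\big)^2}{1-py_t}=1-\frac{p(1-p)\big(1-\sqrt{1-y_t}\big)^2}{1-py_t}\le e^{-p(1-p)y_t^2/4}.$$
It follows that
$$\sqrt{H_t}\,\exp\Big(\frac{p(1-p)}8\sum_{s=1}^{t\wedge T}y_s^2\Big)$$
is a nonnegative supermartingale with initial value at most $1$. We have $H_T=e^{-|\mathscr C|/k}$ and $(1-e^{-1})^2>1/3$. Fatou's lemma and (4.1) now give (2.1).

For $p<p_c$, Jensen's inequality applied to (2.1) yields
$$p(1-p)\,\mathbb E\sum_{t\ge1}a_t(k)^2\le12\chi/k.$$
Also $a_0(k)^2\le\pi(k)\le\chi/k$. Thus $\|a(k)\|^2\le13/k$. ∎

### 4.2 Proof of Proposition 2.3

**Lemma 4.1 (Tightness, after [18]).** *Let $K$ be the cluster of a vertex $v$ for percolation on any subgraph of $G$. If $m$ is admissible for $W$, then for every integer $\ell\ge0$,*
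$$\mathbb P\big(|K\cap W|\ge(2\ell+1)m\big)\le e^{-\ell}\,\mathbb P(|K|\ge m).$$

*Proof.* On the event in question, take a finite occupied tree rooted at $v$ that contains $K\cap W$. Choose a vertex $u$, as far from the root as possible, that together with its descendants includes at least $m$ points of $W$. The subtree of each child of $u$ contains at most $m-1$ such points.

Attach these subtrees to $u$ one at a time, until at least $m$ points of $W$ have been collected. The resulting tree contains at most $2m-2$ of them. Remove it, keeping the vertex $u$.

After $\ell$ repetitions, the remaining tree contains $v$ and at least $m$ points of $W$. The $\ell+1$ trees are bond-disjoint. So $\{|K|\ge m\}$ occurs disjointly from $\ell$ disjoint occurrences of $\{M(W)\ge m\}$. The BK inequality [6] completes the proof. ∎

By Lemmas 3.1(i) and 4.1, for all $t,j\ge0$,
$$\mathbb P_t\big(|D_t\cap W|\ge(2j+1)m\big)\le e^{-j}a_t(m).$$
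Therefore
$$\mathbb E_t\big(|D_t\cap W|-(2\ell+1)m\big)_+\le2m\sum_{j\ge\ell}e^{-j}a_t(m)\le4e^{-\ell}m\,a_t(m).$$
This gives (2.4). With $\ell=0$, it gives
$$f_t(W)\le\mathbb E_t\big[|D_t|\wedge m\big]+4m\,a_t(m)\le5\sum_{k\le m}a_t(k),$$
which is (2.3). There are countably many choices of $t,W,m,\ell$, so the bounds hold simultaneously. For $t=0$, only Lemma 4.1 is needed, and it holds for every $p$. ∎

## 5 The diffusive estimate: Proof of Proposition 2.4

We may assume that $4/3<q<3/2$, so that the conjugate exponent satisfies $3<q'<4$. By Young's inequality, $\tau_{p_c}^{\star3}(0)\le\|\tau_{p_c}\|_{3/2}^3<\infty$. This is the triangle condition. Aizenman and Newman [3] proved that it implies
$$\chi(p)\asymp(p_c-p)^{-1}\qquad\text{as }p\nearrow p_c.\tag{5.1}$$
By the Hausdorff–Young inequality and $|\hat\tau_p|\le\chi(p)$, the square diagram satisfies
$$\square(p):=\sup_x\tau_p^{\star4}(x)\le\int|\hat\tau_p(k)|^4\frac{d^dk}{(2\pi)^d}\le C\chi(p)^{4-q'}=o(\chi(p)).\tag{5.2}$$
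Let $S(p)=\sum_x|x|^2\tau_p(x)$, where $|\cdot|$ is the Euclidean norm. It is finite for $p<p_c$ by exponential decay.

**Lemma 5.1 (Growth of the second moment).** *There is a constant $C_1$ such that, for every $L\ge2$ and all sufficiently small $\varepsilon>0$ (depending on $L$),*
$$S(p_c-\varepsilon)\le C_1L^2\,S(p_c-L\varepsilon).$$

*Proof of Proposition 2.4, given Lemma 5.1.* Iterating the lemma and then taking $L$ large gives $S(p_c-\varepsilon)\le\varepsilon^{-2+o(1)}$. For $p=p_c-\varepsilon$, define $R$ by $R^2=2S(p)/\chi(p)$. By (5.1), $R\le\varepsilon^{-1/2+o(1)}$. Markov's and Hölder's inequalities give
$$\frac{\chi(p)}2\le\sum_{|x|\le R}\tau_p(x)\le CR^{d/q'}.$$
Comparison with (5.1) yields $d\ge2q'>6$. ∎

We now prove Lemma 5.1. Fix $L$, and let $p=p_c-\varepsilon$ and $p_1=p_c-L\varepsilon$. Write $\chi=\chi(p)$, $\square=\square(p)$ and $S_1=S(p_1)$. The symbols $O$ and $o$ refer to $\varepsilon\to0$ with $L$ fixed.

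### 5.1 Decomposition of a connection

Declare bonds independently *plain*, *marked* or vacant, with probabilities $p_1$, $p-p_1$ and $1-p$. Plain and marked bonds are occupied. We use the BK inequality in its form for general product spaces [22]. By (5.1),
$$\kappa:=2d(p-p_1)\chi\le C_0L,$$
with $C_0$ independent of $L$. For a function $F$ of $x$ and the configuration, write
$$\mathcal M[F]=\sum_x\mathbb E\big[F\,\mathbf 1_{\{0\leftrightarrow x\}}\big].$$

On $\{0\leftrightarrow x\}$, choose a self-avoiding occupied path from $0$ to $x$ with the smallest possible number $N$ of marked bonds. These bonds cut it into plain pieces, with displacements $U_0,\dots,U_N$. The BK inequality gives
$$\mathcal M\Big[\binom Nj\Big]\le\kappa^j\chi,\qquad \mathcal M\Big[\sum_i|U_i|^2\Big]\le(1+\kappa)^2S_1,\tag{5.3}$$
$$\mathcal M\Big[\sum_{i<j}|U_i|^2|U_j|^2\Big]\le2d(p-p_1)(1+\kappa)^3S_1^2=O(S_1^2/\chi).\tag{5.4}$$
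Each factor $1+\kappa$ accounts for a stretch of path that is either absent, or consists of one marked bond and an occupied connection.

The marked *pivotal* bonds for $0\leftrightarrow x$ cut the connection into *segments*. Let $U_i'$ be the displacement of the $i$th segment if its endpoints are joined by a plain path, and let $U_i'=0$ otherwise. Let $\mathcal B$ be the event that the endpoints of some segment are not joined by a plain path, and put
$$Q=\sum_{j\ge i+2}U_i'\cdot U_j'.$$
By minimality of $N$, the nonzero $U_i'$ form a subsequence of $(U_i)$. Outside $\mathcal B$, the two sequences coincide. Hence
$$\Big|\sum_iU_i\Big|^2\le3\sum_i|U_i|^2+2Q+4\cdot\mathbf 1_{\mathcal B}\sum_{i<j}|U_i||U_j|.\tag{5.5}$$

Now cut the connection at all of its pivotal bonds. On $\mathcal B$, one of the resulting doubly connected parts has endpoints that are not joined by a plain path. Each of two bond-disjoint paths across this part then contains a marked bond. The BK inequality and (5.2) give
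$$\mathcal M[\mathbf 1_{\mathcal B}]\le\chi^2\big(2d(p-p_1)\big)^2\,\square=\kappa^2\square=o(\chi).$$
By Hölder's inequality, (5.3) and (5.4),
$$\mathcal M\Big[\mathbf 1_{\mathcal B}\sum_{i<j}|U_i||U_j|\Big]\le\mathcal M[\mathbf 1_{\mathcal B}]^{1/4}\,\mathcal M[N^4]^{1/4}\,\mathcal M\Big[\sum_{i<j}|U_i|^2|U_j|^2\Big]^{1/2}=o(S_1).$$

Since $\tau_{p_1}\le1$ and $\chi(p_1)\to\infty$, we have $\chi(p_1)=o(S_1)$. Thus $\mathcal M[N^2]=O(\chi)=o(S_1)$. Using $|x|^2\le2N^2+2|\sum_iU_i|^2$ and (5.5), we arrive at
$$S(p)\le6(1+\kappa)^2S_1+4\mathcal M[Q]+o(S_1).\tag{5.6}$$

### 5.2 The cross terms

It remains to prove the upper bound $\mathcal M[Q]\le o(S_1)$.

For vertices $w,a$, let $V(w,a)$ be the vector $U_0'$ associated with the connection from $w$ to $a$, and let $V(w,a)=0$ if $w\nleftrightarrow a$. This vector is determined by the collection of self-avoiding occupied paths from $w$ to $a$, with their marks. For percolation on any subgraph of $\mathbb Z^d$, the BK inequality gives
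$$\sum_a\mathbb E|V(w,a)|^2\le(1+\kappa)S_1.\tag{5.7}$$

Let $\partial\mathscr C$ be the set of directed bonds $(u,w)$ with $u\in\mathscr C$ and $w\notin\mathscr C$. Put $\lambda=(p-p_1)/(1-p)=O(1/\chi)$, and define
$$\mathcal N[F]=\lambda^2\,\mathbb E\Big[\frac1{|\mathscr C|}\sum_{(u,w),(u',w')\in\partial\mathscr C}\ \sum_{a,a'}F\Big].$$

Consider a term $U_i'\cdot U_j'$ of $Q$. The marked pivotal bond ending segment $i$ differs from the one starting segment $j$. Making both vacant multiplies the probability by $\lambda^{-2}$ and leaves three distinct clusters. This operation is reversed by marking the two bonds. By translation invariance, we may place the origin uniformly in the middle cluster. Since segment $i$ is now traversed backwards,
$$\mathcal M[Q]=-\mathcal N\big[V(w,a)\cdot V(w',a')\,\mathbf 1_{\{w\nleftrightarrow w'\}}\big].\tag{5.8}$$
All sums converge absolutely, because subcritical clusters have finite moments of every order.

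Given $\mathscr C$, the configuration on $\mathbb Z^d\setminus\mathscr C$ is independent percolation. Let $\omega'$ be a conditionally independent copy of it. Define:

- $V'=V(w',a')$, computed in $\omega'$;
- $V''=V(w',a')$, computed in $\omega'$ after deleting the vertices of $\mathscr C(w)$, with $V''=0$ if $w'\in\mathscr C(w)$.

Here $\mathscr C(w)$ is the cluster in the original configuration. Conditioning on it, and on its internal configuration, shows that (5.8) equals $-\mathcal N[V(w,a)\cdot V'']$. On the other hand, conditional independence gives a square:
$$\mathcal N[V(w,a)\cdot V']=\lambda^2\,\mathbb E\Big[\frac1{|\mathscr C|}\Big|\sum_{(u,w)\in\partial\mathscr C}\sum_a\mathbb E[V(w,a)\mid\mathscr C]\Big|^2\Big]\ge0.$$
Therefore
$$\mathcal M[Q]\le\mathcal N\big[|V(w,a)|\,|V'-V''|\big].\tag{5.9}$$

The integrand in (5.9) vanishes unless $w\leftrightarrow a$ and some self-avoiding $\omega'$-occupied path from $w'$ to $a'$ meets $\mathscr C(w)$. Call this event $\mathcal H$. Summing over a meeting point $z$ and a branch point $y$, the BK inequality gives
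$$\mathbb P(\mathcal H\mid\mathscr C)\le\sum_{y,z}\tau(w,y)\tau(y,a)\tau(y,z)\,\tau(w',z)\tau(z,a').$$
The sum of the right side over $a,a'$ is $\chi^2\tau^{\star3}(w-w')$. Moving the origin to $u$ and using $\mathbb P(u'\in\mathscr C)=\tau(u')$, we obtain
$$\mathcal N[\mathbf 1_{\mathcal H}]\le(2d\lambda\chi)^2\,\square=o(\chi).$$

Next, apply (5.7) first to $V'$ and $V''$, conditionally on the original configuration, and then to $V(w,a)$. Since $|\partial\mathscr C|\le2d|\mathscr C|$,
$$\mathcal N\big[|V(w,a)|^2|V'-V''|^2\big]\le4(2d\lambda)^2\chi\,(1+\kappa)^2S_1^2=O(S_1^2/\chi).$$
The Cauchy–Schwarz inequality in (5.9) now gives $\mathcal M[Q]\le o(S_1)$. Together with (5.6) and $\kappa\le C_0L$, this proves Lemma 5.1. ∎

## 6 Proofs of Theorems 1.1, 1.3, 1.4 and 1.5

Throughout this section, $G=\mathbb Z^d$ and $p=p_c$.

### 6.1 The volume exponents

*Proof of Theorem 1.3.* Let $\delta>1$ and $q=(\delta+1)/2$. Hölder's inequality gives $A_\delta\le\sum_x\tau(x)^q$. Conversely, at most $A_\delta s^{-q}$ vertices satisfy $\tau(x)\ge s$. So $A_\delta<\infty$ implies $q_*\le q$. By Theorem 1.2,
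$$2q_*-1\le\delta_*\le\max\{2,\,2q_*-1\}.$$
If $q_*\ge3/2$, this is the claimed identity. If $q_*<3/2$, then the triangle condition holds by Young's inequality, and $d\ge7$ by Proposition 2.4. ∎

*Proof of Theorem 1.1.* Put $b=d-2+\eta\geq0$. Proposition 2.4 gives $b\le2d/3$, and $q_*=d/b$. Set $\delta=2d/b-1$ and $d_f=d-b/2$, so that
$$d_f/\delta=b/2,\qquad d_f(1-1/\delta)=d-b.$$
By Theorem 1.3,
$$\pi(n)\le n^{-1/\delta+o(1)}.\tag{6.1}$$

We have $\tau(\Lambda_r)=r^{d-b+o(1)}$, and
$$\mathbb E\big[M(\Lambda_r)^2\big]\le|\Lambda_r|\,\tau(\Lambda_{2r})=r^{2d_f+o(1)}.$$
Let $m_r$ be the least integer admissible for $\Lambda_r$. Both $m_r$ and $\mathbb EM(\Lambda_r)$ are then at most $r^{d_f+o(1)}$. By (2.5) and (6.1),
$$r^{d-b+o(1)}\le m_r^{1-1/\delta+o(1)},$$
so $m_r=r^{d_f+o(1)}$. Minimality gives $\mathbb EM(\Lambda_r)\ge(m_r-1)/e$. This proves the claim about $d_f$.

For the lower bound on $\pi(n)$, (2.5) gives
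$$\tau(\Lambda_r)\le5\sum_{k\le n}\pi(k)+5m_r\pi(n).\tag{6.2}$$
Take $r=\lceil n^{(1+\varepsilon)/d_f}\rceil$. By (6.1), the first term on the right is negligible compared with the left side. Hence
$$\pi(n)\ge r^{-b/2+o(1)}=n^{-(1+\varepsilon)/\delta+o(1)}.$$
Letting $\varepsilon\searrow0$ completes the proof. ∎

*Proof of Theorem 1.4.* Now $\tau(W)\le C|W|^{1-b/d}$ for every finite $W$. Thus $A_\delta<\infty$ with $\delta>2$, and Theorem 1.2 gives $\pi(n)\le Cn^{-1/\delta}$. The preceding proof applies with constants in place of the $o(1)$ terms. In (6.2), take $r=\lceil Ln^{1/d_f}\rceil$ with $L$ a large constant.

Finally, the expected number of clusters with at least $m$ vertices in $\Lambda_r$ is at most $|\Lambda_r|\pi(m)/m$. Take $m=\lceil\varepsilon r^{d_f}\rceil$ and use $d_f(1+1/\delta)=d$. ∎

### 6.2 Long clusters

The next lemma uses (3.1) pathwise, rather than in expectation.

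**Lemma 6.1 (Long clusters have large volume).** *Suppose that $\tau(x)\le C|x|^{-b}$ for some $b\in(0,1)$. Fix $\varepsilon>0$ and $L<\infty$. For all large $r$, and all $n\le r^L$ with $\pi(n)\ge r^{-b/2+\varepsilon}$,*
$$\mathbb P\big(0\leftrightarrow\partial\Lambda_r,\ |\mathscr C|\le n\big)\le r^{-L}.$$

*Proof.* By Theorem 1.2, $\pi$ decays polynomially. Clusters are therefore finite, so (2.1), (2.4) and (3.1) hold at $p_c$. Let
$$\ell=\lceil(\log r)^2\rceil,\qquad \mathcal A=\{x:r/2\le\|x\|_\infty\le r\}.$$

For $x\in\mathcal A$, the martingale $Z_t$ of Section 3 starts from $Z_0\ge\pi(n)-\tau(x)\ge\pi(n)/2$. On $\{x\in\mathscr C\}$ it ends at zero, so
$$\sum_{t=1}^T(\omega_t-p)g_t(x)\ge\pi(n)/2.$$
By the Azuma–Hoeffding inequality, the probability that this occurs while $\sum_{t\ge1}g_t(x)^2\le\pi(n)^2/\ell$ is at most $e^{-\ell/2}$. Thus, outside an event of probability at most $|\Lambda_r|e^{-\ell/2}$,
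$$\sum_{t\ge1}g_t(x)^2\ge\pi(n)^2/\ell\qquad\text{for all }x\in\mathscr C\cap\mathcal A.\tag{6.3}$$

Suppose that (6.3) holds, that $0\leftrightarrow\partial\Lambda_r$, and that $|\mathscr C|\le n$. Choose $W\subseteq\mathscr C\cap\mathcal A$ with one vertex of each possible sup-norm, so that $r/2\le|W|\le r$.

Every $W'\subseteq W$ of size $i$ satisfies $\sum_{x,y\in W'}\tau(x,y)\le Ci^{2-b}$. By (2.2), it has an admissible integer of size at most $Ci^{1-b/2}$. Since (2.4) holds for all sets simultaneously, the $i$th largest value of $g_t$ on $W$ is at most $Ci^{-b/2}(\ell a_t(n)+e^{-\ell})$. As $b<1$,
$$\sum_{x\in W}g_t(x)^2\le Cr^{1-b}\big(\ell^2a_t(n)^2+e^{-2\ell}\big).$$
Sum over $1\le t\le T\le2dn$ and compare with (6.3). This gives
$$\frac{r^{1-b+2\varepsilon}}{2\ell}\le Cr^{1-b}\Big(\ell^2\sum_{t\ge1}a_t(n)^2+2dn\,e^{-2\ell}\Big).$$
Hence $\sum_{t\ge1}a_t(n)^2\ge r^\varepsilon$ for large $r$. By (2.1) with $k=n$, this occurs together with $|\mathscr C|\le n$ with probability at most $\exp\big(\tfrac12-p(1-p)r^\varepsilon/24\big)$. Both exceptional probabilities decay faster than any power of $r$. ∎

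*Proof of Theorem 1.5.* Let $b=d-2+\eta\in(0,1]$. Lemma 6.1 applies with any exponent $b'\in(0,b)$. Fix $0<\varepsilon<b'/2$, and let $n$ be the largest integer with $\pi(n)\ge r^{-b'/2+\varepsilon}$. By Theorem 1.2, $n$ is at most a power of $r$. Therefore, for large $r$,
$$\mathbb P(0\leftrightarrow\partial\Lambda_r)\le\pi(n+1)+r^{-1}\le2r^{-b'/2+\varepsilon}.$$
This gives the upper bound $r^{-b/2+o(1)}$. For the lower bound, independence in disjoint boxes shows that $\tau(x)\le\mathbb P(0\leftrightarrow\partial\Lambda_r)^2$ whenever $\|x\|_\infty=2r+1$.

It remains to count spanning clusters. Since $b\le1<2d/3$, the proof of Theorem 1.1 applies and gives $\pi(n)=n^{-1/\delta+o(1)}$, with $d_f=d-b/2$ and $d_f/\delta=b/2$.

Fix $\varepsilon\in(0,1)$ and let $R\ge r$. Consider the clusters that meet $\Lambda_r$ and have diameter in $[R,2R)$. They lie in $\Lambda_{3R}$, and each of their vertices is connected to distance $\lfloor R/2\rfloor$. We split them according to volume.

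- Apply Lemma 6.1 with $b'$ close to $b$. The expected number of these clusters with at most $R^{(1-\varepsilon)d_f}$ vertices decays faster than any power of $R$.
- The expected number of the others is at most
$$|\Lambda_{3R}|\,R^{-b/2+o(1)}\,R^{-(1-\varepsilon)d_f}=R^{\varepsilon d_f+o(1)}.$$

Sum these bounds over $R=2^jr\le r^{4d/b}$. By the one-arm bound, clusters of diameter at least $r^{4d/b}$ contribute at most $|\Lambda_r|\,r^{-2d+o(1)}=o(1)$. Hence
$$\mathbb EN_r\le r^{4\varepsilon d\,d_f/b+o(1)}.$$
Since $\varepsilon$ is arbitrary, the theorem follows. ∎
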